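\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\Def}{Def}

\begin{document}

\title{Expanders at all scales exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite connected graph of maximum degree three in which all metric balls, of every centre and radius, are expanders with a common expansion constant. This disproves a conjecture of Benjamini. We also show that the conjecture is true for graphs of purely exponential growth.
\end{abstract}

\maketitle

\section{Introduction}

A finite graph is an \emph{$\eta$-expander} if every set $U$ of at most half its vertices has at least $\eta|U|$ neighbours outside $U$. An infinite connected graph of bounded degree is an \emph{expander at all scales} if, for some $\eta>0$, every ball $B(x,r)$ induces an $\eta$-expander.

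Benjamini conjectured that no such graph exists. The question appears for Cayley graphs in \cite{B}, where he proved that expanders are not hyperbolic, a result made sharp by Malyshev \cite{M}. The conjecture for all graphs of bounded degree is stated in \cite[Section 3]{BK} and \cite[Conjecture 1.1]{FvL}. The main known results are the following.
\begin{itemize}
\item The balls about \emph{one} vertex can be uniform expanders: put an expander on each level of a binary tree (Benjamini and Kozma \cite{BK}).
\item The conjecture holds for graphs with Property A, including Cayley graphs of hyperbolic and linear groups. This follows from the work of Brodzki, Niblo, \v Spakula, Willett and Wright \cite{BNSWW}; see \cite{FvL}.
\item Its analogue with heat kernels in place of balls holds for every graph of bounded degree (Fr\k{a}czyk and van Limbeek \cite{FvL}).
\end{itemize}

We show that the conjecture is false.

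\begin{thm}\label{main}
There are $\eta>0$ and an infinite connected graph of maximum degree $3$ in which every ball induces an $\eta$-expander.
\end{thm}

The stronger conjecture in \cite{FvL}, that every graph of bounded degree has a hyperfinite sequence of balls, therefore fails too. We do not settle the versions for Cayley graphs or for sequences of finite graphs. The next result shows one constraint that any example must meet.

\begin{prop}\label{pinched}
If $C^{-1}\lambda^r\le |B(x,r)|\le C\lambda^r$ for all $x,r$ and some $C,\lambda>1$, then the graph is not an expander at all scales.
\end{prop}

The only outside result used in the proofs is the existence of expanders: for some $\eta_0>0$ there is a cubic $\eta_0$-expander on every even number $n\ge4$ of vertices (see \cite{Bo}).

\subsection*{The idea}
A vertex is a word divided into blocks. From any vertex $x$ one can start a new block and write an arbitrary word in it. We join these words by an expander, as in \cite{BK}, and call them the \emph{core} of the ball about $x$. The difficulty is that the ball also contains the cores of all the intermediate vertices.

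To favour the core of $x$, we let a young block grow slightly faster, but make it erase logarithmically many earlier symbols. Erasing symbols of $x$ loses no volume, since they are fixed. Erasing symbols written after leaving $x$ does lose volume. Further edges let the start of the last block perform a binary search for the best position. We show that from each vertex far from the core, this search leads to a larger family of vertices in the ball. This gives expansion for sets of every size.

\section{A weighted graph}

We first build a graph $\Gamma$ of bounded degree with bounded positive integer edge lengths. Parallel edges are allowed. We fix integers
\[
1\ll N_1\ll N_2\ll N_3\ll N_4\ll N\ll \kappa\ll a,
\]
each large in terms of the previous ones. Constants in $O(\cdot)$ are absolute. A \emph{bounded} quantity may depend on these parameters, but not on a vertex or a radius.

Let $v(t)$ be the $2$-adic valuation of $t\ge1$. Let $h(t)$ be the number of binary digits of $t$, with $h(0)=0$; thus $i<h(t)$ if and only if $2^i\le t$. A \emph{scale} is an integer $i\ge0$. Divisibility by a negative power of $2$ is no condition.

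\subsection{Blocks and skeletons}
A \emph{block} is a quadruple $\psi=(\ell,g,j,\tau)$ of integers, with \emph{length} $\ell\ge0$, with $0\le g,j\le h(\ell)$, and with \emph{flag} $\tau\in\{0,1\}$. We write $\ell_\psi,g_\psi,j_\psi$ and $h_\psi=h(\ell_\psi)$. The block is \emph{closed} if $g=0$. For $\ell\ge1$ its \emph{parent} is
\[
\bigl(\ell-1,\ \min\{h(\ell-1),\,g+\mathbf 1_{v(\ell)=g}\},\ \min\{h(\ell-1),j\},\ \tau\bigr).
\]
A block counts as its own ancestor. Between lengths $\ell'\le\ell$, the scale $i$ is \emph{crossed} if $v(p)=i$ for some $p\in(\ell',\ell]$.

\begin{lem}\label{anc}
Let $(\ell',g',j',\tau)$ be an ancestor of $(\ell,g,j,\tau)$, and put $h'=h(\ell')$. Then $j'=\min(j,h')$, $g'\ge\min(g,h')$, and
\[
g'=\min\{h',\max\{g,h(\ell-\ell')\}\}+O(1).
\]
The conditions $i<h$ and $i<g$ can differ for the two blocks only at crossed scales $i$.
\end{lem}

\begin{proof}
Let $\tilde g$ evolve by the parent rule without the minimum. By induction $g'=\min(h',\tilde g)$. The first increase of $\tilde g$ occurs within $2^{g+1}$ steps. After an increase to the value $i$, the next comes $2^{i-1}$ or $3\cdot2^{i-1}$ steps later. This gives the statements about $g'$. The rest can be checked one step at a time.
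\end{proof}

A \emph{skeleton} is a nonempty finite sequence of blocks. A \emph{forward step} either replaces the last block by a child (a \emph{growth step}) or appends a block of length $0$ (a \emph{push}). There is at most one route of forward steps from one skeleton to another.

Let $J(S)$ be the set of scales $i$ for which the last block of $S$ with $h>i$ exists and has $g\le i$. Put
\[
\Phi(S)=a\sum_{\psi\in S}(\ell_\psi+1)
+\kappa\sum_{\psi\in S}(14h_\psi-25g_\psi+4j_\psi)-50\kappa|J(S)|.
\]
Suppose $S=(\dots,\varphi,\chi)$ with $\chi$ closed. Below $\max(h_\varphi,h_\chi)$, the set $J(S)$ omits exactly the interval $[h_\chi,g_\varphi)$. Hence, if the earlier blocks and $\ell_\varphi+\ell_\chi$ are fixed,
\begin{equation}\label{phi}
\Phi(S)/\kappa=\text{const}+14\min(h_\varphi,h_\chi)-25g_\varphi
+50(g_\varphi-h_\chi)_++4(j_\varphi+j_\chi)+O(1).
\end{equation}

\subsection{Vertices}
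The blocks of a skeleton occupy consecutive intervals of a tape, a block of length $\ell$ having $\ell$ positions. Each position holds a \emph{letter} of $a$ bits, made of two \emph{cells} and some padding. A cell $e$ has $q(e)\kappa$ bits and an erasing cost $c(e)$, where
\[
(q,c)=(12,6)\ \text{ for first cells},\qquad (q,c)=(5,2)\ \text{ for second cells}.
\]
Number the positions of a block $\psi$ from $1$. For each $i<g_\psi$ it has the following \emph{cells of scale $i$}.
\begin{itemize}
\item Its \emph{register} is the first cell at position $2^i$.
\item If $i\ge1$ and $\ell_\psi\ge3\cdot2^i$, its \emph{lamp} is the second cell at the last position of valuation $i$.
\end{itemize}
The \emph{successor} of such a cell is the first later block $\omega$ with $h_\omega>i$. The cell is \emph{live} if it has no successor. Otherwise it is \emph{buried}, except that a lamp with $i\le j_\omega$ is \emph{exempt}. Live and buried cells are \emph{special}. All other cells, including exempt lamps, are \emph{plain}. The \emph{status} of a cell (live, buried or plain) depends only on the skeleton.

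In a forward step a cell becomes special only when its position is created, and buried cells stay buried. Growth to length $\ell$ changes statuses only at scale $v(\ell)$.

A \emph{vertex} of $\Gamma$ consists of a skeleton, a letter at each position, and a \emph{mark}, either \emph{exposed} or \emph{shielded}, on each special cell. An exposed buried cell is called \emph{dead}, and is required to have value $0$.

\subsection{Moves}
A \emph{move} joins two skeletons, possibly equal, and can be made in either direction. It declares some cells \emph{open} or \emph{half-open}. These declarations apply only to cells that are special at one or both ends. \emph{Every cell that is special at exactly one end is open.} The moves, and their further open cells, are as follows.

\smallskip
\textbf{(M1) Forward steps.} Growth to length $\ell$ opens the register of scale $v(\ell)$ of the growing block.

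\smallskip
\textbf{(M2) Slides.} These join $S=(\dots,\varphi,\chi)$ to $S'=(\dots,\varphi',\chi')$, where $\chi,\chi'$ are closed and have the same flag, $\varphi'$ is an ancestor of $\varphi$, and
\[
d:=\ell_\varphi-\ell_{\varphi'}=\ell_{\chi'}-\ell_\chi .
\]
Tape positions stay in place; only the boundary moves. Put $s=\min(g_\varphi,j_\chi)$. For some $1\le n\le N$, called the \emph{size}, we require one of the following.
\begin{itemize}
\item \emph{Short slide:} $d\le2^{s+n}$, $2^{s-n}\mid d$, $|j_{\chi'}-j_\chi|\le n$ and $h_\varphi-h_{\varphi'}\le n$.
\item \emph{Long slide:} each of $h_\chi,g_\varphi,h_{\varphi'}$ is within $n$ of $s$, $2^{s-n}\mid \ell_{\varphi'}-\ell_\chi$, and $|j_{\chi'}-\max(j_\varphi,j_\chi)|\le n$.
\end{itemize}
A slide opens the cells of $\varphi$ whose status changes. It also opens the registers of $\varphi$ whose scale is at least $s-N$ and is crossed between $\ell_{\varphi'}$ and $\ell_\varphi$.

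\smallskip
\textbf{(M3) Edits.} The last block $\chi$ is closed and the skeleton does not change. Put $j=j_\chi$. Choose a scale $i\in[j-N,j]$, and let $\psi$ be the last block before $\chi$ with $h_\psi>i$. Choose $p\ge1$ with $2^{j-N}\mid p$ and $|p-\ell_\psi|<2^j$. The cells of $\psi$ of scale $v(p)$ are open. If $p$ is a power of $2$ and $p>\ell_\psi$, consider also the last block before $\psi$ with $h>v(p)$, if there is one. Its cells of scale $v(p)$ are half-open, and its lamp of that scale is open if $j_\psi\ge v(p)$.

\smallskip
\textbf{(M4) Changes to a closed last block $(\ell,0,j,\tau)$.} One may change its flag. One may \emph{resize} it to $(\ell-1,0,\min(j,h(\ell-1)),\tau)$, deleting the last position. Or one may \emph{mix} it, replacing its word by a neighbour in a fixed cubic $\eta_0$-expander on the $2^{a\ell}$ words. The last two require $\ell\ge1$.

\smallskip
\textbf{(M5) Relays.} Suppose there are at least two blocks and the last is closed. Remove it, make a move, and put it back together with its word. If its flag is $0$, the inner move must be of type (M1)--(M4). If its flag is $1$, the inner move must itself be a relay. The open and half-open cells are those of the inner move.

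\begin{lem}\label{small}
The number of moves at a skeleton is bounded in terms of $N$. A slide of size $n$ changes $O(n)$ statuses and changes $\Phi$ by $O(n\kappa)$. In any move, $O(N)$ cells are open, half-open or change status; $J$ changes by $O(N)$ elements; and $\Phi-a\sum(\ell_\psi+1)$ changes by $O(N\kappa)$.
\end{lem}

\begin{proof}
This is immediate for (M1), (M3) and (M4). For a slide, the statuses at scale $i$ are determined by the position of the lamp of $\varphi$ and the five conditions
\[
i<h_\varphi,\quad i<g_\varphi,\quad i\le j_\varphi,\quad i<h_\chi,\quad i\le j_\chi .
\]
For $i<s-n$ these conditions do not change, and the lamp of $\varphi$ is exempt at both ends.

In a short slide the five parameters change by $O(n)$, by Lemma~\ref{anc}, and $O(n)$ scales above $s-n$ are crossed. In a long slide $\varphi$ and $\varphi'$ have no cells of scale above $s+n$, and $h_{\chi'}=h_\varphi+O(n)$. At all but $O(n)$ of the scales above $s+n$, the block $\chi'$ therefore replaces $\varphi$ as successor, with the same exemptions. This bounds the status changes. The claims about $J$ and $\Phi$ follow from \eqref{phi} and the sentence before it.

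Given either end of a slide, $s$ is known up to $O(N)$. The divisibility conditions then leave a number of choices for the lengths that is bounded in terms of $N$. The same holds for the parameters $g$ and $j$.

Finally, appending the same closed block at both ends of a move creates no new differences in status or in $J$. The flags determine the depth of a relay. So relays satisfy the same bounds, at every depth.
\end{proof}

\subsection{Edges}
Two vertices over the ends of a move are joined by an edge if, on their common positions and apart from the replacement of a word in a mixing move,
\begin{itemize}
\item the padding agrees;
\item the marks agree, except on open cells;
\item the values agree, except on cells that are open, or dead at one end, or half-open and exposed at both ends.
\end{itemize}
Each cell $e$ whose value changes, other than by mixing, incurs a \emph{surcharge}: $c(e)\kappa$ if it is dead at one end, and $20\kappa$ otherwise. An edge of type (M1) has a further surcharge of $20\kappa$ for each cell that is shielded after the forward step but not before it.

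The length of an (M1) edge is the increase of $\Phi$ in the forward step plus the surcharges. Every other edge has length $3a$ plus the surcharges. So the lengths are $a+O(N\kappa)$ and $3a+O(N\kappa)$ respectively. Along a path, the terms forward step, growth step and push always refer to (M1) edges traversed forwards, never to relays.

The degrees in $\Gamma$ are at most $2^{a+O(N\kappa)}$, and at most $2^{O(N\kappa)}$ forward steps end at a given vertex. The graph is connected: reversing forward steps leads to a single empty block, whose flag can be changed.

\subsection{Forward paths}
Suppose the skeleton of $y$ is obtained from that of $z$ by forward steps. Call a position or cell of $y$ \emph{old} if it exists in $z$, and \emph{new} otherwise. An old cell is \emph{free} if one of these forward steps opens it. It is \emph{passive} in $y$ if it has the same mark as in $z$ (when special) and the same value as in $z$ (unless dead).

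The \emph{defect} of a cell $e$ is the sum of two terms:
\begin{itemize}
\item $20$ if $e$ is shielded in $y$ but not in $z$;
\item if $e$ is old and has different values in $y$ and $z$, then $c(e)$ when it is dead in $y$, and $20$ otherwise.
\end{itemize}
Let $\Def_z(y)$ be the total defect.

\begin{lem}\label{fwd}
A path of forward steps from $z$ to $y$ exists if and only if the old padding agrees and every old cell that is not free is passive. The shortest such path has length $\Phi(y)-\Phi(z)+\kappa\Def_z(y)$.
\end{lem}

\begin{proof}
The conditions are necessary by the edge rules. A forward step increases $\kappa\Def_z$ by at most its surcharge, which gives the lower bound.

Conversely, create each new letter with its final value, shielding only the cells that are shielded in $y$. A free old cell either becomes plain at a step that opens it, or is a register that is opened while live. Give it its final value, and its final mark if it has one, at that step. The one exception is a cell that is to be dead: expose it, and let its value change when it is buried. The surcharges total $\kappa\Def_z(y)$.
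\end{proof}

For a word $w$ of $t$ letters, let $z[w]$ be obtained from $z$ by appending the block $(t,0,0,0)$ carrying $w$, with all old cells passive. Let $L_z(t)$ be the length of the shortest forward path to $z[w]$; it does not depend on $w$. Since $j=0$ exempts no lamp, no old cell is free along this path.

\section{Rerouting paths}

Fix a centre $x$. A path $\gamma$ from $x$ to $y$ is \emph{standard} if the last block of $y$ is closed and $\gamma$ consists of
\[
\text{a path }\gamma_0,\quad u\ge0\text{ growth steps},\quad\text{a push},\quad t\ge0\text{ growth steps}.
\]
We take $u$ maximal, so $\gamma_0$ does not end with a growth step. Let $z$ be the end of $\gamma_0$, and $k$ the length of the last block of $z$. The skeleton of $y$ is $S=(\dots,\varphi,\chi)$, with $\ell_\varphi=k+u$ and $\ell_\chi=t$. Write
\[
g=g_\varphi,\qquad j=j_\chi,\qquad s=\min(g,j).
\]
Unless stated otherwise, old, new, free, passive and defect refer to $z$.

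Let $\gamma$ have length at most an integer \emph{budget} $b$. A \emph{rerouting} with parameters $(\Delta,f,\Lambda)$ is a set of $2^f$ vertices at bounded distance from $y$ such that:
\begin{itemize}
\item each is the end of a standard path of length at most $b-\Delta$;
\item $y$ can be recovered from any one of them, together with $x$, a \emph{record} of $\Lambda$ bits, and a \emph{label}.
\end{itemize}
The label comes from a set whose size depends only on $N$, and it determines $(\Delta,f,\Lambda)$. The \emph{gain} is $\Delta+f-\Lambda$.

In our reroutings the label lists the moves made and the marks of the affected cells. For each such cell, it also says whether its value in $y$ is unchanged, is zero, equals its value in $x$, or is in the record. By Lemma~\ref{small} there are few enough labels. A rerouting with $f=0$ can be followed by another, and the parameters add. We compose at most three.

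\subsection{Sliding}
Consider a slide from $S$ to $S'$ as in (M2), with $d\le u$. Put $u'=u-d$, $g'=g_{\varphi'}$ and $j'=j_{\chi'}$, and assume
\begin{equation}\label{room}
d=0\quad\text{or}\quad h(u')>s-N.
\end{equation}
A cell is \emph{released} if it is new, buried in $S$ and plain in $S'$. It is a \emph{victim} if it is buried in $S'$ but not in $S$. A cell buried in $S'$ by $\varphi'$ or an earlier block is also buried in $S$. This gives the following rule.

\begin{itemize}
\item[(V)] A victim of scale $i$ belongs to the last block before $\chi'$ with $h>i$, and $i<h_{\chi'}$. If it is a register, then $i\ge h_\chi$ or $g\le i<g'$. If it is a lamp, then $i>j'$, and moreover $i\ge h_\chi$, or $i\le j$, or $i$ is crossed.
\end{itemize}

\begin{lem}\label{slide}
There is a rerouting to vertices with skeleton $S'$, with $|\Delta|,f,\Lambda=O(N\kappa)$ and gain at least
\[
\Phi(S)-\Phi(S')+\kappa\sum_{e\text{ released}}q(e)-\kappa\sum_{e\text{ victim}}\bigl(q(e)+c(e)\bigr).
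\]
It keeps $\gamma_0$. If the first sum is omitted, we can take $f=0$.
\end{lem}

\begin{proof}
Call a cell \emph{disturbed} if its status changes, or if it is free on the route to $S$ but not on the route to $S'$. Obtain $y'$ from $y$ by changing only disturbed cells. Make the old ones passive. Expose the new ones that are special in $S'$, and keep the values of the new ones unless they become dead. Finally, give the released cells arbitrary values; omit this to have $f=0$. By Lemma~\ref{fwd}, $\gamma_0$ extends to a standard path to $y'$, saving
\[
\Delta=\Phi(S)-\Phi(S')+\kappa\bigl(\Def_z(y)-\Def_z(y')\bigr).
\]

We check that $y$ and $y'$ are adjacent. A cell whose status changes is open, unless it belongs to a block before $\varphi$ and is special at both ends. In that case it is passive in both $y$ and $y'$, which the edge rules allow. A disturbed cell whose status does not change is a register of $\varphi$ whose scale $i$ is crossed by the slide, but not between $k$ and $k+u'$. Then $u'<2^{i+1}$, so $i\ge s-N$ by \eqref{room}, and the cell is open.

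Each disturbed cell contributes to the gain $\kappa$ times its decrease in defect, plus its arbitrary bits, minus its recorded bits. Note that $q+c\le18$.

Let $e$ be old. Its defect in $y'$ is at most $c(e)$. If its defect in $y$ is at least $20$, we record its value and the contribution is nonnegative. Otherwise it is dead in $y$, or has the same value in $y$ as in $z$. Then nothing needs recording and the defect does not increase, unless $e$ is dead in $y'$ only. In that event it is a victim and contributes at least $-(q+c)\kappa$.

Let $e$ be new. Its defect in $y'$ is $0$. If it is released, then in $y$ it is dead or has defect $20$, so it contributes at least $q\kappa$. Otherwise its value needs recording only if it is a victim.
\end{proof}

\subsection{The history of a cell}
Let $e$ be exposed and live in $z$. Its \emph{history} is the longest final segment of $\gamma_0$ on which $e$ is exposed, live, of constant value, and not opened by any edge.

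We call $e$ \emph{recent} if its history is preceded by a growth step. This step opens $e$ and brings the block $\psi$ of $e$ to a length $\ell_0$ whose valuation is the scale of $e$. For a lamp, $\ell_0$ is its position in $\psi$. The \emph{age} of $e$ is $\ell-\ell_0$, where $\ell$ is the length of $\psi$ in $y$.

\begin{lem}\label{cheap}
If we allow $\gamma_0$ to be modified, then in Lemma~\ref{slide} each old victim that is opened by the slide and is not recent may be charged $\max(c,q-c)$ instead of $q+c$. This charge is $6$ for a register and $3$ for a lamp.
\end{lem}

\begin{proof}
By the previous proof we may assume that the victim $e$ is exposed in $z$ and has the same value in $y$ as in $z$. It is live in $z$, since it is not buried in $S$. There are four possibilities.

\emph{The history is all of $\gamma_0$.} The value of $e$ can be read from $x$. So it needs no record, and the charge is at most $c$.

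\emph{The preceding edge opens $e$.} This edge is not a forward step, so we can shield $e$ throughout its history without lengthening $\gamma_0$. Then $e$ is shielded in $y'$ and keeps its value. This is allowed because the slide opens $e$. The charge is $0$.

\emph{The cell is dead before the preceding edge.} If its value in the history is $0$, the charge is $0$. Otherwise replace that value by $0$. This saves $c\kappa$ on the preceding edge and makes the defect in $y'$ zero. We record the value, so the charge is $q-c$.

\emph{The cell is half-open on the preceding edge and changes value.} Keep the earlier value instead. This saves $20\kappa\ge(q+c)\kappa$.

The modifications for different cells are independent.
\end{proof}

A recent cell of sufficient age shows that the path is wasteful.

\begin{lem}\label{short}
Suppose $\gamma_0$ does not end with a push. Let $e$ be a recent cell of scale $i$ in the block $\psi$, and assume one of the following.
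\begin{enumerate}
\item The age of $e$ is at least $2^{i+1}$.
\item The age of $e$ is at least $2^{j-N}$, we have $j-N\le i<j$, and $\psi$ is the last block of $y$ before $\chi$ with $h>i$.
\end{enumerate}
Then there is a rerouting with $\Delta=a-O(N\kappa)$, $f=0$ and $\Lambda=O(N\kappa)$.
\end{lem}

\begin{proof}
Let $z_0$ be the first vertex of the history. Its last block is $\psi$, of length $\ell_0$. In this proof old, free and passive refer to $z_0$.

\emph{Step 1: what the history can change.}
Throughout the history $e$ is live. So $\psi$ is not closed, and all later blocks have $j\le h\le i$. Relays pass only through closed blocks. Hence the blocks before $\psi$ do not change, and $\psi$ is only ever replaced by an ancestor or a descendant. It never crosses scale $i$, since that would open $e$. Thus $\psi$ remains a descendant of its initial state, with length in $[\ell_0,\ell_0+2^{i+1})$. In particular, every skeleton on $\gamma$ after $z_0$ can be obtained from that of $z_0$ by forward steps. The old padding, and the old cells that are plain in $z_0$, never change.

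Put $p^*=\ell_0+2^i$ and $i^*=v(p^*)$. This is the only integer of valuation greater than $i$ in $(\ell_0-2^i,\ell_0+3\cdot2^i)$. An edit in the history selects $\psi$ or a later block, and a number $p$ at distance less than $2^i$ from the length of that block. By the list of moves, an old cell that is opened, is half-opened or changes status in the history is therefore
\begin{itemize}
\item[($\alpha$)] a cell of $\psi$ of scale at most $i$ or of scale $i^*$; or
\item[($\beta$)] when $p^*$ is a power of $2$, a cell of scale $i^*$ in the last block before $\psi$ with $h>i^*$.
\end{itemize}
In case ($\beta$), the truth of $j_\psi\ge i^*$ is constant after $z_0$, because $2^{i^*-1}\le\ell_0$. A cell of type ($\beta$) can be opened only if it is a lamp and $j_\psi\ge i^*$. Otherwise its mark is constant, and its value changes only if it is exposed.

\emph{Step 2: a nearby vertex.}
Obtain $y'$ from $y$ by making passive every old cell that is not free. Only cells of types ($\alpha$) and ($\beta$) can change, since the part of $\gamma$ after $z$ follows the forward route from the skeleton of $z_0$ to $S$.

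If $\ell\ge p^*$, the listed cells of scale $i^*$ are free or already passive. A cell of type ($\alpha$) and scale $i'\le i$ is free if $\ell-\ell_0\ge2^{i'+1}$. So $y'=y$ under hypothesis (1).

Under hypothesis (2), the remaining cells of scale $i'\le i$ have $i'\ge j-N$. Each can be corrected by an edit that selects $\psi$ and a number $p$ of valuation $i'$ within $2^{i'}$ of $\ell$. If $\ell<p^*$, then $p^*-\ell\le2^i<2^j$, and the edit with $p=p^*$ corrects the cells of scale $i^*$. So $y'$ is reached from $y$ by $O(N)$ edits. We record the values that are changed.

\emph{Step 3: the saving.}
Follow $\Phi+\kappa\Def_{z_0}$ along $\gamma$ from $z_0$. A forward step increases it by at most the length of the step. By Lemma~\ref{small}, any other edge increases it by at most its length minus $a$. There is at least one such edge, namely the last edge of $\gamma_0$. So the part of $\gamma$ after $z_0$ has length at least
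\[
\Phi(y)-\Phi(z_0)+\kappa\Def_{z_0}(y)+a.
\]
We have $\Def_{z_0}(y')\le\Def_{z_0}(y)+O(N)$. Replace this part by the forward path to $y'$ given by Lemma~\ref{fwd}. The resulting path is standard.
\end{proof}

\section{Every path can be improved or ends near a core}

Let $X_t$ be the set of vertices $x[w]$ with $w$ of length $t$.

\begin{prop}\label{alt}
For every standard path with end $y$ and budget $b$, one of the following holds.
\begin{enumerate}
\item There is a rerouting with $|\Delta|=O(N\kappa)$ and gain at least $2\kappa$.
\item There is a rerouting with $a/2\le\Delta\le3a$, $f=0$ and $\Lambda\le\Delta/2$.
\item The vertex $y$ is at bounded distance from some $X_t$ with $|L_x(t)-b|\le a$.
\end{enumerate}
\end{prop}

\begin{proof}
We measure gains and changes of $\Phi$ in units of $\kappa$. They are computed from Lemma~\ref{anc}, formula \eqref{phi}, rule (V) and Lemma~\ref{slide}. Every slide below has size $O(N_4)$ and satisfies \eqref{room}. Each case assumes that the earlier ones do not apply.

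\medskip
\emph{Case 1: $\min(h(u),h_\chi)\ge s+N_1+3$.}
Make the short slide with $d=2^{s+N_1}$ and $j'=\max(j,s+N_1)$. Both $u$ and $t$ are at least $4d$. Let $n$ be the number of scales in $[s,s+N_1)$ that are below $g$. Then $g'-g=N_1-n+O(1)$, and $\Phi$ drops by at least $25(N_1-n)-4N_1-O(1)$. There are at most $N_1-n+O(1)$ victims.

If $n>0$, then $j=s$. The lamps of $\varphi$ with scales $s<i<s+n$ exist and are new, because $u\ge4d$. They are released. The gain is at least
\[
25(N_1-n)-4N_1-18(N_1-n)+5n-O(1)\ge N_1-O(1),
\]
so (1) holds.

\medskip
\emph{Case 2: $h(u)\ge h_\chi+N_2+3$ and $\max(g,h(k))\ge h_\chi+N_2$.}
Since Case 1 fails, $g,j\ge h_\chi-O(N_1)$. Make the short slide with $d=2^{h_\chi+N_2}$ and $j'=h_{\chi'}=h_\chi+N_2+1$. Let $n$ be the number of scales in $[h_\chi,h_\chi+N_2)$ that are below $g$. Then $\Phi$ drops by at least
\[
-14N_2+25(N_2-n)+50n-4N_2-O(N_1)=7N_2+25n-O(N_1).
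\]
The victims are registers of $\varphi$, with scales in $[h_\chi-O(N_1),h_\chi+N_2]$.

If $n=N_2$, the gain is at least $(32-18)N_2-O(N_1)$. Otherwise $h(k)\ge h_\chi+N_2$. Then $\gamma_0$ does not end with a push, and all victims but at most one are old. The slide opens them. If one of them, of scale $i$, is recent, its age is at least $u\ge2^{i+1}$, and Lemma~\ref{short} gives (2). If none is recent, Lemma~\ref{cheap} gives a gain of at least $(7-6)N_2-O(N_1)$.

\medskip
\emph{Reduction to tight paths.}
Call the path \emph{tight} if $h(u)\le s$. Suppose Cases 1 and 2 fail and the path is not tight. We slide to a value $u'$ with $h(u')=s$.

If $h(u)<h_\chi+N_2+3$, then $h(u)\le s+O(N_2)$. Use the short slide with $u'\equiv u\pmod{2^{s-1}}$ and $j'=j$. Otherwise $h_\chi,g,h(k)\le s+O(N_2)$. Use the long slide with
\[
k+u'\equiv t\pmod{2^{s-1}},\qquad j'=\min\{h_{\chi'},\max(j,j_\varphi)\};
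\]
here $h_{\chi'}\ge h_\varphi-2$. In both cases the size is $O(N_2)$, and the new path is tight by Lemma~\ref{anc}.

We make this rerouting with $f=0$, losing $O(N_2)$. It now suffices to treat tight paths, provided that our gains absorb this loss.

For a tight path, \emph{truncating to $m$ digits}, where $m<h(u)$, means the short slide with $h(u')=m$, $u'\equiv u\pmod{2^{m-1}}$ and $j'=j$. Since $d<2^s$, we have $g'\le g+O(1)$ and $h_{\chi'}\le h_\chi+1$, and at most one scale above $j$ is crossed. So a truncation has $O(1)$ victims.

\medskip
\emph{Case 3: $h(u)>h(k)+N_3$.}
Truncate to $h(u)-N_3$ digits. Both $h_\varphi$ and $g$ equal $h(u)+O(1)$ and decrease by $N_3+O(1)$, while $h_\chi\ge h(u)$. So $\Phi$ rises by at most $11N_3+O(1)$. The registers of $\varphi$ with scales strictly between $h(u')$ and $h(u)$ are released. The gain is at least $(12-11)N_3-O(1)$, so (1) holds.

\medskip
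\emph{Case 4: $\gamma_0$ ends with a push.}
Now $k=0$, so $h(u)\le N_3$. Slide to $u'=0$, keeping $j$ and taking $f=0$. The block before the last is now empty. Delete it by a relay, changing the last flag before and afterwards if necessary. The resulting vertex is reached by the same path with one push omitted. This saves $a$ and needs no further record, so (2) holds.

\medskip
\emph{Case 5: $j>N_4$.}
Put $j'=j-N_4$. If $h(u)>j'$, first truncate to $j'$ digits, with $f=0$. Since $h(u)\le h(k)+N_3$, the numbers $h_\varphi$ and $g$ change by $O(N_3)$, so the loss is $O(N_3)$. We may now assume $u<2^{j'}$.

Make the slide with $d=0$ that replaces $j$ by $j'$. Then $\Phi$ drops by $4N_4$. The victims are lamps, at most one for each scale in $(j',j]$, and the slide opens them. At most one is new. Charge $O(1)$ for that one and for scale $j$, and consider the rest.

If one of them is recent and has age at least $2^{j'}$, Lemma~\ref{short} gives (2). Otherwise each block contains at most one recent victim, since their positions in the block are multiples of $2^{j'}$. Let $n$ be the number of recent victims.

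Let $\psi$ contain a recent victim and not be the earliest such block. By (V), the scale $h_\psi-1$ lies in $(j',j)$, and $\psi$ is the last block before $\chi$ with $h>h_\psi-1$. But $\psi$ has no lamp of that scale, as $\ell_\psi<3\cdot2^{h_\psi-1}$. So at least $n-1$ of the scales have no victim, and $2n\le N_4+1$. By Lemma~\ref{cheap} the total charge is at most
\[
7n+3(N_4-2n)+O(1)\le\tfrac72N_4+O(1).
\]
The gain is at least $N_4/2-O(N_3)$, so (1) holds.

\medskip
\emph{Case 6: $j\le N_4$.}
Now $u<2^{N_4}$. Slide to $u'=0$ and $j'=0$, with $f=0$. Up to its last flag, the new endpoint is $z[w]$ for some word $w$, of length $t'$ say. Moreover
\[
\operatorname{length}(\gamma_0)+L_z(t')\le b+O(N\kappa).
\]
If $\gamma_0$ is empty, then $z[w]\in X_{t'}$. We get (2) if $L_x(t')\le b-a$, and (3) otherwise.

If $\gamma_0$ is not empty, let its last edge go from $z^-$ to $z$. It is not a forward step. With a suitable last flag, the relay of this edge joins $z[w]$ to $z^-[w]$. Indeed, the appended block changes no marks, and changes only the values of cells that become dead.

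The number $L_z(t')$ depends on $z$ only through $J(z)$ and the exposed live cells with nonzero values. So $L_{z^-}(t')=L_z(t')+O(N\kappa)$ by Lemma~\ref{small}. Rerouting to $z^-[w]$ thus saves the length of the last edge of $\gamma_0$, up to $O(N\kappa)$.

The record consists of $O(N\kappa)$ bits, together with one letter if $z$ has more positions than $z^-$. In that event the edge is not of type (M1), so $\Delta=3a-O(N\kappa)$ and $\Lambda=a+O(N\kappa)$. Otherwise we can take $\Delta=a-O(N\kappa)$ and $\Lambda=O(N\kappa)$. In both cases (2) holds.
\end{proof}

\section{Expansion}

For a ball $B$ of $\Gamma$ and $U\subseteq B$, let $U^R$ be the set of points of $B$ within distance $R$ of $U$ in $\Gamma$.

\begin{prop}\label{coarse}
There is $R$ such that $|U^{2R}|\ge\frac65|U|$ for every ball $B$ of $\Gamma$ and every $U\subseteq B$ with $|U|\le|B|/2$.
\end{prop}

\begin{proof}
Let $B=B(x,r)$ with $r$ an integer. We may assume $r\ge a$, since smaller balls have bounded diameter. We have $L_x(0)=a$ and $L_x(t+1)-L_x(t)=a+O(\kappa)$. Let $X=X_t$ for the largest $t$ with $L_x(t)\le r$. Then $X\subseteq B$, and the mixing edges form an $\eta_0$-expander on $X$. Resizing joins each point of any $X_t$ to $X_{t+1}$ and, if $t\ge1$, to $X_{t-1}$.

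Choose $C_0=O(N\kappa)$ to bound the error terms in the edge lengths, in the exponents of the degree bounds, and in Proposition~\ref{alt}(1). Put $\varepsilon=4C_0/a$. As $a$ is large, $\varepsilon C_0\le\kappa$, and the reroutings in Proposition~\ref{alt} satisfy
\begin{equation}\label{theta}
\theta\Delta+f-\Lambda\ge\kappa\qquad\text{for both }\theta=1\pm\varepsilon .
\end{equation}

\emph{Step 1: spreading mass.}
For each pair $(y,b)$ such that some standard path of length at most $b$ ends at $y$, fix such a path and an outcome of Proposition~\ref{alt}. Outcomes (1) and (2) send $(y,b)$ to $(y',b-\Delta)$, with $y'$ uniform in the rerouting. Outcome (3) stops the process.

For $y\in B$, start at $(y^+,r+a)$, where $y^+$ is obtained by a push with flag $0$. Run the process for $T$ steps, where $T$ is a large constant. If it can stop in that time, then $y$ is within a distance $R_1=R_1(T)$ of $X$, by resizing.

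Place unit mass on each $y\in B$ farther than $R_1$ from $X$. For a given label, at most $2^\Lambda$ pairs lead to a given pair, and each sends it the fraction $2^{-f}$ of its mass. There are at most $2^{\kappa-1}$ labels. By \eqref{theta} and induction, the mass at any pair $(y',b)$ after $T$ steps is at most
\begin{equation}\label{mass}
2^{-T}\,2^{\theta(r+a-b)}\qquad\text{for both }\theta=1\pm\varepsilon .
\end{equation}

\emph{Step 2: returning to the ball.}
Here $C$ denotes bounded constants that do not depend on $T$. Fix $b$.

If $b>r$, move the mass at $(y',b)$ back along its path to the last vertex reached within length $r$. It travels at most $b-r+4a$. Degrees are at most $2^{a+C_0}$ and edge lengths are at least $a-C_0$. So each vertex receives mass from at most $C2^{(1+\varepsilon)(b-r)}$ vertices $y'$.

If $b\le r$, take $\lfloor(r-b)/(a+C_0)\rfloor$ forward steps. The first is a push. The others are growth steps with $g=h$, $j=0$ and uniformly random letters. The mass stays in $B$. Each growth step multiplies the largest mass by at most $2^{C_0-a}$, so altogether it is multiplied by at most $C2^{-(1-\varepsilon)(r-b)}$.

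By \eqref{mass}, each value of $b$ contributes at most $C2^{-T}$ to each vertex of $B$. There are at most $6aT+1$ values of $b$. Fix $T$ so that the total at each vertex is at most $1/2$. All the mass has travelled a bounded distance.

\emph{Step 3: conclusion.}
We claim that, for a suitable bounded $R$, every $U\subseteq B$ satisfies
\begin{equation}\label{dich}
|U^R|\ge\tfrac32|U|\qquad\text{or}\qquad|U^R\cap X|>\tfrac12|X| .
\end{equation}
If at least three quarters of $U$ is farther than $R_1$ from $X$, Step 2 gives the first alternative. Otherwise $|U^{R_1}\cap X|$ is at least a constant times $|U|$, since degrees are bounded. A bounded number of steps in the expander $X$ then gives one of the alternatives.

Now suppose $|U|\le|B|/2$ and $|U^{2R}|<\frac65|U|$. Put $W=B\setminus U^{2R}$, so that $|W|>\frac25|B|$. By \eqref{dich}, $U^R$ contains more than half of $X$. It is disjoint from $W^R$, so \eqref{dich} for $W$ gives $|W^R\setminus W|>|B|/5$. But $W^R\setminus W\subseteq U^{2R}\setminus U$, which has fewer than $|B|/10$ points. This is a contradiction.
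\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Discard loops, and keep only a shortest edge from each parallel class. Let $2^p$ bound the degrees of $\Gamma$. Form a gadget from $2^p$ binary trees of depth $p$ by joining leaf $i$ of tree $i'$ to leaf $i'$ of tree $i$ whenever $i\ne i'$. Any two roots are at distance exactly $\rho=2p+1$.

Replace each vertex of $\Gamma$ by a gadget. Replace each edge of length $L$ by a path of length $(\rho+1)L-\rho$ between roots, using each root at most once. The resulting graph $G$ is infinite and connected, and has maximum degree $3$. Choose a vertex $\iota(y)$ in the gadget of each $y$. Every vertex of $G$ is at bounded distance from the image of $\iota$, and
\[
d_G(\iota(y),\iota(y'))-(\rho+1)\,d_\Gamma(y,y')
\]
is bounded.

Let $H$ be a ball of $G$ of radius $r$. If $r$ is bounded, then $H$ is a connected graph of bounded size, so assume $r$ is large. Choose $x$ with $\iota(x)$ near the centre of $H$. Let $B$ be the ball of $\Gamma$ about $x$ of radius $(r-C)/(\rho+1)$, where $C$ is a large constant.

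Then $\iota(B)\subseteq H$. Points of $B$ within distance $2R$ have images joined by a path of bounded length inside $H$. Every vertex of $H$ is also joined to $\iota(B)$ by a path of bounded length inside $H$: move a bounded distance towards the centre, and then to the nearest image point. Since degrees are bounded, each edge lies on a bounded number of all these paths.

Partition $H$ into two parts with $m$ edges between them, and pull the partition back to $B$. By Proposition~\ref{coarse} and the first family of paths, the smaller part of $B$ has size at most a constant times $m$. By the second family, so does the corresponding part of $H$. Thus the balls of $G$ have uniformly positive edge expansion, and hence uniformly positive vertex expansion.
\end{proof}

\section{Purely exponential growth}

\begin{proof}[Proof of Proposition~\ref{pinched}]
Suppose all balls are $\eta$-expanders. Choose positive integers $K,T,M$ with
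\[
\lambda^K\ge2C^2,\qquad(1+\eta)^T>4C^3,\qquad M>2C\lambda^T,
\]
and put $R=2MK$. Fix a vertex $o$ and a spanning tree of geodesics from $o$. The set $Y=B(o,R)\setminus B(o,MK)$ has at least $\lambda^R/(2C)$ points.

For $y\in Y$ and $0\le m\le M$, let $x_m(y)$ be the ancestor of $y$ at distance $mK$ from $o$, and put $H_m(y)=B(x_m(y),R-mK)$. These balls contain $y$ and decrease with $m$. So $H_m(y)\cap B(y,T)$ changes at most $C\lambda^T$ times. Hence, for some $m<M$, at least half of the points $y\in Y$ satisfy
\[
H_m(y)\cap B(y,T)=H_{m+1}(y)\cap B(y,T).
\]
Group these points by $x_{m+1}(y)$, which determines both balls and takes at most $C\lambda^{(m+1)K}$ values. Some group $A$, with balls $H_m\supseteq H_{m+1}$, satisfies $|A|\ge|H_{m+1}|/(4C^3)$.

The $T$-neighbourhood of $A$ in $H_m$ lies in $H_{m+1}$, and $|H_{m+1}|\le|H_m|/2$. Expansion of $H_m$ gives $(1+\eta)^T|A|\le|H_{m+1}|$, contradicting the choice of $T$.
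\end{proof}

\end{document}
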